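\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\cd}{{\rm cd}}
\newcommand{\Cyl}{{\rm Cyl}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\HH}{{\mathcal H}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\begin{document}
\title[Movability and dualizing modules]{Movability of homology classes\\ and dualizing modules of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the additive structure of the cohomology $H^*(G;\Z G)$ of a group with a finite classifying space. The dualizing module of a Bieri--Eckmann duality group is torsion-free, and it is an old question whether it must be free abelian. We show that the answer is negative: for every $n\geq 3$ there is a word hyperbolic duality group of dimension $n$ whose dualizing module contains $\Z[1/2]$. Its homology at infinity is not semistable in degree $n-1$. For hyperbolic groups the bound $n\geq 3$ is sharp. We also construct a torsion-free hyperbolic group of cohomological dimension three over $\Q$ and two over every finite prime field, and we prove that no algorithm computes the cohomological dimension of torsion-free hyperbolic groups. The starting point is the criterion of Farber and Sch\"utz for an integral homology class to be movable to infinity.
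\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the cohomology at infinity $H^*(G;\Z G)$ of a group $G$ with a finite classifying space. Following R.~Bieri and B.~Eckmann \cite{BE}, one calls $G$ a duality group of dimension $n$ if there are a module $D$ and natural isomorphisms
\begin{equation}\label{duality}
H^j(G;A)\,\cong\, H_{n-j}(G;D\otimes A)
\end{equation}
for all $j$ and all coefficient modules $A$. The dualizing module $D$ is then $H^n(G;\Z G)$, and it is torsion-free. The question whether $D$ is always a {\it free} abelian group goes back to the early years of the theory, see \cite[\S 9]{Bi} and \cite[VIII.10]{Br}. More generally, one asks whether the groups $H^n(G;\Z G)$ are always free abelian modulo torsion. By work of R.~Geoghegan and M.~Mihalik this amounts to a Mittag-Leffler property of the homology at infinity, called semistability; see \cite{GM} and \cite[Chapter 13]{Ge}. Our main objective is to answer both questions in the negative for every $n\geq 3$.

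In the familiar cases the answer is positive. For arithmetic groups and mapping class groups, $D$ is the homology of a wedge of spheres. For Coxeter groups \cite[Chapter 8]{Da} and right-angled Artin groups \cite{JM}, each $H^n(G;\Z G)$ is a direct sum of cohomology groups of finite complexes. Such sums may have torsion, as M.~Bestvina and G.~Mess observed \cite{BM}, but modulo torsion they are free.

We rely on an idea of M.~Farber and D.~Sch\"utz \cite{FS}. They consider homology classes of a free abelian covering of a finite complex which can be moved to infinity in a given direction. Over a field these are precisely the classes annihilated by a nonzero polynomial. Over $\Z$ the polynomial must have lowest coefficient $1$, and so monodromies which are not algebraic integers obstruct movability. For instance, a class $z$ with $z=2tz$ in an infinite cyclic covering moves to both ends over $\Q$, but may move to only one end over $\Z$. In Part I we show that this discrepancy is exactly what prevents the compactly supported cohomology of the covering from being free modulo torsion.

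The coverings in which this happens are not contractible. Part II supplies the geometry needed to reproduce their cohomology in a contractible space. We remove a vertex from a negatively curved complex and insert a circle, or any aspherical complex, in its place. The operation is a variant of the reflection group trick of M.~Davis \cite[Chapter 11]{Da} and of relative hyperbolization \cite{DJW}, \cite{Bel}, \cite{MY}. Mess \cite{Me} used the reflection trick to obtain divisible elements in the group itself; here divisibility appears in the cohomology at infinity. We apply the operation to a hyperbolized version of the standard complex of a right-angled Artin group. The Cohen--Macaulay condition which we impose on it comes from work of N.~Brady and J.~Meier \cite{BrM}.

In Part III we compute the cohomology of the resulting groups (Theorem \ref{main}). For every $n\geq 3$ we obtain a word hyperbolic duality group of dimension $n$ with
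\begin{equation}\label{answer}
D\,\cong\,\Big(\bigoplus_{1}^{\infty}\Z[1/2]\Big)\oplus F,
\end{equation}
where $F$ is free abelian (Theorem \ref{dual} and Corollary \ref{final}). The method has three further consequences for torsion-free hyperbolic groups. First, $H^3(G;\Z G)$ can be a nonzero rational vector space (Corollary \ref{modules}). Secondly, one can have $\cd_\Q G=3$ and $\cd_{\F_p}G=2$ for all primes $p$ (Corollary \ref{fields}); in the examples derived from Coxeter groups in \cite{BM} and \cite{Dr} it is the rational dimension which is smaller. Thirdly, it is undecidable whether the \v Cech cohomology group $\check H^2(\partial G;\Z)$ of the boundary vanishes (Corollary \ref{undec}). D.~Epstein asked for an algorithm computing the cohomology of $\partial G$, see \cite{Bes}. Thus there is none, if computing a group is to include recognizing the zero group.

The case $n=2$ for arbitrary finitely presented groups is the homological form of the semistability conjecture, and we do not settle it. For hyperbolic groups $H^2(G;\Z G)$ is known to be free, as a consequence of the local connectivity of connected boundaries; see \cite{BM}, \cite{Sw}, \cite{GM}. In this class the range $n\geq 3$ is therefore best possible.

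The parts of the paper are related as follows:
$$\begin{array}{ccccc}
\mbox{Part I}&&&&\mbox{Part II}\\
&\searrow&&\swarrow&\\
&&\mbox{Part III}&&
\end{array}$$
Apart from the definitions in \S\ref{basic}, nothing from Part I is needed in Part II.

\specialsection*{\bf Part I: Movable classes and divisible classes}

This part deals with coverings of finite complexes. We relate movability of homology classes to freeness of compactly supported cohomology, and we prepare the maps which serve as input in Part III.

\section{Basic definitions}\label{basic}

Complexes are CW complexes and maps are taken to be cellular. Coefficient modules are left modules, so that cohomology with coefficients in a group ring is a right module.

Let $X$ be a finite connected complex with fundamental group $\pi$. If a finite pair $(Z,Z')$ is mapped to $X$, then $H^*(Z,Z';\Z\pi)$ is the compactly supported cohomology of the induced covering of the pair. If $\pi$ is a subgroup of $G$, then $\Z G$ is free over $\Z\pi$, and therefore
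\begin{equation}\label{induce}
H^j(Z,Z';\Z G)\,\cong\, H^j(Z,Z';\Z\pi)\otimes_{\Z\pi}\Z G.
\end{equation}
Additively this is a direct sum of $[G:\pi]$ copies of $H^j(Z,Z';\Z\pi)$.

\begin{definition}
Let $f:B\to X$ be a map from a nonempty finite complex, with mapping cylinder $\Cyl(f)$. For a $\Z\pi$-module $A$ put
$$H^j(f;A)=H^j(\Cyl(f),B;A).$$
We abbreviate $H^j(f;\Z\pi)$ to $H^j(f)$.
\end{definition}

The number of vertices of a simplex $\sigma$ will be denoted by $|\sigma|$.

\begin{definition}
A finite simplicial complex $L$ of dimension $n-1$ is {\it locally Cohen--Macaulay} if for every nonempty simplex $\sigma$ the reduced integral homology of the link of $\sigma$ vanishes outside degree $n-|\sigma|-1$. The empty link has reduced homology $\Z$ in degree $-1$.
\end{definition}

The link has dimension at most $n-|\sigma|-1$, so its homology is then free abelian.

Now let $K$ be a finite aspherical complex with fundamental group $G$. We will use the following criterion, see \cite{BE} and \cite[VIII.10.1]{Br}: $G$ is a duality group of dimension $n$ if and only if $H^j(G;\Z G)=0$ for $j\neq n$ and $H^n(G;\Z G)$ is torsion-free.

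Let $N$ run over those subcomplexes of the universal covering $\tilde K$ which contain all but finitely many cells. Then
$$H^n(G;\Z G)=\varinjlim H^n(\tilde K,N),\qquad H_n(\tilde K,N)\cong\tilde H_{n-1}(N).$$

\begin{definition}\label{semi}
The homology at infinity of $G$ is {\it semistable in degree $n-1$} if for every $N$ there is $N'\subset N$ such that the maps $H_n(\tilde K,N'')\to H_n(\tilde K,N)$, $N''\subset N'$, all have the same image.
\end{definition}

We need only the following easy part of the theory in \cite{GM}.

\begin{lemma}\label{ml}
Suppose that the homology at infinity of $G$ is semistable in degree $n-1$. Then any element of $H^n(G;\Z G)$ which is divisible by all powers of $2$ has finite order.
\end{lemma}

\begin{proof}
Represent the element by $u\in H^n(\tilde K,N)$ and choose $N'$ as in Definition \ref{semi}. For each $k$ there is $N''\subset N'$ such that the image of $u$ in $H^n(\tilde K,N'')$ is divisible by $2^k$. The values of $u$ on the image of $H_n(\tilde K,N')$ are thus divisible by every $2^k$, so they vanish. Hence the image of $u$ in $H^n(\tilde K,N')$ lies in the subgroup $\Ext(H_{n-1}(\tilde K,N'),\Z)$. This subgroup is finite, because the pair has finitely many relative cells.
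\end{proof}

\section{A criterion for freeness}

Let $B$ be a finite connected complex and let $f:B\to S^1$ be surjective on fundamental groups. Let $\tilde f:\tilde B\to\R$ be a lift of $f$ to the infinite cyclic covering. Denote by $t$ the covering transformation which increases $\tilde f$ by $1$, and put $\Lambda=\Z[t,t^{-1}]$.

A homology class of $\tilde B$ is {\it movable to $+\infty$} if for every $c$ it has a representative in $\{\tilde f>c\}$. Movability to $-\infty$ is defined symmetrically. We use the rank one case of \cite[Theorems 4 and 5]{FS}, which goes back to earlier work of Farber cited there:
\begin{enumerate}
\item[(i)] A class in $H_q(\tilde B;\Q)$ is movable to a given end if and only if it is annihilated by a nonzero element of $\Q[t,t^{-1}]$.
\item[(ii)] A class in $H_q(\tilde B;\Z)$ is movable to $+\infty$ if and only if it is annihilated by an element of $\Lambda$ with lowest coefficient $1$. The same holds for $-\infty$ and the highest coefficient.
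\end{enumerate}

Let $T_q\subset H_q(\tilde B;\Q)$ be the space of movable classes. By (i) it is the torsion submodule over $\Q[t,t^{-1}]$, so it has finite dimension. An {\it algebraic unit} is an algebraic integer whose inverse is also an algebraic integer.

\begin{theorem}\label{criterion}
For each $q$ the following conditions are equivalent:
\begin{enumerate}
\item[(A)] Every class $z\in H_q(\tilde B;\Z)$ whose rational image is movable has a nonzero integer multiple $kz$ which is movable to both ends over $\Z$.
\item[(B)] All eigenvalues of $t$ on $T_q$ are algebraic units.
\item[(C)] The abelian group $H^{q+1}(B;\Lambda)$ is free modulo torsion.
\end{enumerate}
In {\rm (A)} we require $k\neq 0$, but $kz=0$ is allowed.
\end{theorem}

\begin{proof}
(A) $\Rightarrow$ (B). By (ii), the space $T_q$ is spanned by cyclic submodules each of which is annihilated by an integral polynomial with highest coefficient $1$, and also by one with lowest coefficient $1$. The first polynomial shows that the eigenvalues are algebraic integers. The second shows the same for their inverses.

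(B) $\Rightarrow$ (A). The characteristic polynomial $\Delta$ of $t$ on $T_q$ is monic, lies in $\Z[t]$ and has constant term $\pm1$. If $z$ maps into $T_q$, then $\Delta z$ has finite order $k$. Hence $\pm\Delta$ annihilates $kz$, and (ii) applies.

(B) $\Leftrightarrow$ (C). Let $H$ be the quotient of $H^{q+1}(B;\Lambda)$ by its $\Z$-torsion, and let $T\subset H$ be the $\Lambda$-torsion submodule. Both are finitely generated over $\Lambda$. The module $H/T$ is torsion-free over $\Lambda$, so it embeds in some $\Lambda^r$ and is free abelian. Therefore (C) holds if and only if $T$ is free abelian.

The universal coefficient theorem over the principal ideal domain $\Q[t,t^{-1}]$ shows that $T\otimes\Q$ has finite dimension and that the eigenvalues of $t$ on it are those on $T_q$. If $T$ is free abelian, then $t$ acts on it by an invertible integer matrix, and (B) follows. Conversely, under (B) the module $T$ is finitely generated over $\Lambda/(\Delta)$, which is a finitely generated abelian group. Being torsion-free over $\Z$, the group $T$ is then free.
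\end{proof}

\section{Maps with prescribed cohomology}

In this section $X$ is a finite connected complex with fundamental group $\pi$.

\begin{lemma}\label{realize}
Let $\alpha:(\Z\pi)^r\to(\Z\pi)^s$ be a homomorphism of right modules and let $i\geq3$. There are a finite connected complex $B$ of dimension at most $\max\{\dim X,i-1\}$ and a map $f:B\to X$ such that for every $\Z\pi$-module $A$
$$H^i(f;A)\cong{\rm Coker}(\alpha\otimes 1_A),\qquad H^{i-1}(f;A)\cong{\rm Ker}(\alpha\otimes 1_A),$$
and $H^j(f;A)=0$ for all other $j$.
\end{lemma}

\begin{proof}
Put $q=i-2$, and let $\alpha$ be left multiplication of columns by the matrix $(a_{kl})$. Form the wedge of $X$ with $q$-spheres $S_1,\dots,S_r$. For $k=1,\dots,s$ attach a $(q+1)$-cell along $\sum_l a_{kl}[S_l]$. When $q=1$ this expression means a product, in any order, of the corresponding conjugates of the loops $S_l^{\pm1}$ by elements of $\pi$. Call the result $B$.

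The attaching maps become null-homotopic when the spheres are collapsed, so there is a retraction $f:B\to X$. The cochain complex $C^*(B,X;A)$ is $\alpha\otimes1_A$, placed in degrees $q$ and $q+1$. The composite inclusion $X\subset B\subset\Cyl(f)$ is a homotopy equivalence. Hence the exact sequence of this triple gives $H^j(f;A)\cong H^{j-1}(B,X;A)$.
\end{proof}

\begin{example}\label{poly}
Let $X=S^1$ and let $\alpha:\Lambda\to\Lambda$ be multiplication by a nonzero polynomial $P$. With $q=i-2$ we get
$$H_q(\tilde B;\Z)\cong\Lambda/(P),\qquad H^i(f)\cong H^{q+1}(B;\Lambda)\cong\Lambda/(P),$$
and $H^j(f)=0$ for $j\neq i$. For $P=1-2t$ the generator of $H_q(\tilde B;\Z)$ is movable to $+\infty$, but no nonzero multiple of it is movable to $-\infty$. Correspondingly, $H^i(f)\cong\Z[1/2]$.
\end{example}

\begin{lemma}\label{skeleton}
Let $f:B\to X$ be a map from a nonempty finite complex and let $n\geq2$. There are a locally Cohen--Macaulay complex $L$ of dimension $n-1$ and a map $f':L\to X$ such that $H^j(f')\cong H^j(f)$ for $j<n$, while the abelian group $H^n(f')$ is the direct sum of $H^n(f)$ and a free abelian group.
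\end{lemma}

\begin{proof}
Replace $B$ by a homotopy equivalent polyhedron, and then by a regular neighborhood of this polyhedron in a Euclidean space. We may thus assume that $B$ is a compact PL manifold of dimension $m\geq n$, with a PL triangulation. Let $L$ be its $(n-1)$-skeleton and $f'=f|_L$. The link of $\sigma$ in $L$ is the $(n-|\sigma|-1)$-skeleton of a sphere or ball of dimension $m-|\sigma|$. So $L$ is locally Cohen--Macaulay.

The groups $H^j(B,L;\Z\pi)$ vanish for $j<n$. The group $H^n(B,L;\Z\pi)$ is a subgroup of the cochain group $C^n(B;\Z\pi)$ and hence is free abelian. The claim follows from the exact sequence
$$H^{j-1}(B,L;\Z\pi)\to H^j(f)\to H^j(f')\to H^j(B,L;\Z\pi),$$
since an extension of abelian groups with free quotient splits.
\end{proof}

\specialsection*{\bf Part II: Replacing vertices by aspherical complexes}

We now turn to geometry. We describe an operation on negatively curved complexes which preserves asphericity and hyperbolicity, and then the complexes to which it will be applied.

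\section{The construction}\label{construction}

Let $Y$ be a finite connected simplicial complex with a piecewise hyperbolic, locally CAT$(-1)$ metric. Let $V$ be a nonempty set of vertices. After subdividing we assume that their closed stars are disjoint. Denote by $Y^\circ$ the subcomplex of simplices which do not meet $V$, and by $S_v\subset Y^\circ$ the link of $v\in V$.

Let $X$ be a finite connected aspherical complex with fundamental group $\pi$, and let $g:Y^\circ\to X$ be any map.

\begin{definition}
The complex $K(Y,V,g)$ is obtained from $Y^\circ$ by attaching, for each $v\in V$, a separate mapping cylinder $X_v=\Cyl(g|_{S_v}:S_v\to X)$ along $S_v$.
\end{definition}

\begin{theorem}\label{aspherical}
The complex $K=K(Y,V,g)$ is aspherical and retracts onto each of the copies of $X$. If $\pi$ is word hyperbolic, then so is $G=\pi_1(K)$.
\end{theorem}

The proof follows the lines of the corresponding results on relative hyperbolization in \cite{DJW}, \cite{Bel} and \cite{MY}.

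\begin{proof}
The map $g$ and the projections of the cylinders define a map $K\to X$ which is the identity on each copy of $X$. Let $\hat K\to K$ be the covering induced from the universal covering of $X$. It is connected, and the preimage of each $X_v$ is contractible. Collapsing these preimages to points $\hat v$, we get a homotopy equivalent complex $\hat Y$.

The complex $\hat Y$ is a covering of $Y^\circ$ with one cone attached along the preimage $\hat S_v$ of each $S_v$. It is thus a simplicial complex with a nondegenerate simplicial map to $Y$. Give its simplices the metrics pulled back from $Y$. There are finitely many shapes, so $\hat Y$ is a complete geodesic space \cite[I.7]{BH}.

The link of $\hat v$ is the covering $\hat S_v$ of $S_v$, and the other vertex links are the same as in $Y$. Each $S_v$ is CAT$(1)$. Hence $\hat S_v$ is locally CAT$(1)$. It has no closed geodesic of length less than $2\pi$, since this would project to a closed local geodesic of the same length in $S_v$. So $\hat S_v$ is CAT$(1)$, and $\hat Y$ is locally CAT$(-1)$ by the link condition \cite[II.5.2, II.5.4]{BH}. By the Cartan--Hadamard theorem \cite[II.4.1]{BH} its universal covering $W$ is CAT$(-1)$, and in particular contractible. Therefore $K$ is aspherical.

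The complex $W$ arises from $\tilde K$ by collapsing every component of the preimage of every $X_v$. So $G$ acts on $W$ by simplicial isometries with quotient $Y$. The stabilizers of the vertices over $v\in V$ are the conjugates of $\pi_1(X_v)\cong\pi$, and all other simplices have trivial stabilizers. The $1$-skeleton of $W$ is quasi-isometric to $W$ by \cite[I.7.45]{BH}, so it is a hyperbolic graph.

We claim that this graph is {\it fine}: each edge lies in only finitely many embedded circuits with a given number $\ell$ of edges. Choose $\varepsilon>0$ such that the $2\varepsilon$-ball about any vertex lies in its open star and is a ball in the hyperbolic cone over its link. Let $c$ be the largest length of an edge. Consider a vertex $w$ of such a circuit. The part of the circuit outside the open $\varepsilon$-ball about $w$ is a path of length at most $c\ell$ which joins the two edges at $w$. The nearest point projection onto the closed ball does not increase distances and takes this path into the $\varepsilon$-sphere. Hence the two edges are at distance at most $c\ell/\sinh\varepsilon$ in the link of $w$. This link covers a finite complex, so its bounded subsets contain finitely many vertices. Each edge of the circuit therefore leaves finitely many possibilities for the next one, and the claim follows.

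Thus $G$ acts on a connected fine hyperbolic graph with trivial edge stabilizers and finitely many orbits of edges. By Bowditch's definition \cite{Bo}, $G$ is hyperbolic relative to the subgroups $\pi_1(X_v)$. A finitely generated group which is hyperbolic relative to word hyperbolic subgroups is word hyperbolic \cite[Corollary 2.41]{Os}.
\end{proof}

\section{Arrangements of closed manifolds}

We need the strict hyperbolization of R.~Charney and M.~Davis \cite[\S 7]{CD}. For fixed $n$, it assigns to a finite simplicial complex $P$ of dimension at most $n$ a finite piecewise hyperbolic, locally CAT$(-1)$ complex $\HH(P)$. To each subcomplex $Q\subset P$ it assigns a locally convex subcomplex $\HH(Q)\subset\HH(P)$, compatibly with unions and intersections. A vertex goes to a vertex, and a closed PL manifold goes to a closed, possibly disconnected, manifold of the same dimension.

\begin{proposition}\label{arrangement}
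Let $L$ be a finite simplicial complex of dimension $n-1$. There are a complex $Y$ as in \S\ref{construction}, a vertex $v$, and full subcomplexes $M_\sigma$ indexed by the simplices of $L$, such that
$$Y=\bigcup_\sigma M_\sigma,\qquad M_\sigma\cap M_\tau=M_{\sigma\cap\tau},\qquad M_\emptyset=\{v\}.$$
Each component of $M_\sigma$ is a closed aspherical manifold of dimension $|\sigma|$ whose fundamental group injects into $\pi_1(Y)$.
\end{proposition}

\begin{proof}
Take a product of pointed circles, one for each vertex of $L$. Let $T^\sigma$ be the coordinate subtorus corresponding to $\sigma$. Triangulate $P=\bigcup T^\sigma$ so that all $T^\sigma$ are subcomplexes. Put $v=\HH(T^\emptyset)$, let $Y$ be the component of $\HH(P)$ containing $v$, and put $M_\sigma=\HH(T^\sigma)\cap Y$. After barycentric subdivisions $Y$ is simplicial and the $M_\sigma$ are full. The last assertion follows from local convexity \cite[II.4.14]{BH}.
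\end{proof}

The next proposition will show that such an arrangement contributes to the cohomology at infinity in one degree only. Compare \cite{JM} and the spectral sequence of Davis and Okun \cite{DO}.

\begin{proposition}\label{concentrated}
Let $L$ be locally Cohen--Macaulay of dimension $n-1$. Let $E$ be a finite complex with a local coefficient system $A$. Suppose that $E$ is a union of subcomplexes $E_\sigma$, $\sigma\in L$, with $E_\sigma\cap E_\tau=E_{\sigma\cap\tau}$ and $E_\emptyset=\emptyset$. If each $H^*(E_\sigma;A)$ is free abelian and concentrated in degree $|\sigma|$, then $H^*(E;A)$ is free abelian and concentrated in degree $n$.
\end{proposition}

\begin{proof}
For a nonempty simplex $\sigma$ let $C_\sigma$ be its dual cone. This is the subcomplex of the barycentric subdivision of $L$ spanned by the barycenters of the simplices $\tau\supseteq\sigma$. Its base $\partial C_\sigma$ is spanned by those with $\tau\neq\sigma$, and is homeomorphic to the link of $\sigma$. Put
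$$E'=\bigcup_{\sigma\neq\emptyset}C_\sigma\times E_\sigma\,\subset\, L\times E,$$
with the coefficients pulled back from $E$.

For an open cell $e$ of $E$ there is a smallest $\sigma$ with $e\subset E_\sigma$. The part of $E'$ over $e$ is then $C_\sigma\times e$, and $C_\sigma$ is contractible. Induction over the skeleta of $E$ shows that the projection induces an isomorphism $H^*(E;A)\cong H^*(E';A)$.

Consider the other projection $E'\to L$. Its fiber over a point of $C_\sigma-\partial C_\sigma$ is $E_\sigma$. Let $E'_k$ be the preimage of $\bigcup_{|\sigma|\geq k}C_\sigma$, so that $E'=E'_1\supset\dots\supset E'_{n+1}=\emptyset$. By excision,
$$H^*(E'_k,E'_{k+1};A)\,\cong\,\bigoplus_{|\sigma|=k}H^*\big((C_\sigma,\partial C_\sigma)\times E_\sigma;A\big).$$
The group $H^*(C_\sigma,\partial C_\sigma)$ is finitely generated, free and concentrated in degree $n-k$. By the K\"unneth formula, every summand on the right is free abelian and concentrated in degree $(n-k)+k=n$. Descending induction on $k$ gives the same conclusion for each $H^*(E'_k;A)$.
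\end{proof}

\specialsection*{\bf Part III: Cohomology at infinity of hyperbolic groups}

In this part the maps of Part I are fed into the construction of Part II. After the general computation we discuss cohomological dimension, and we finish with duality groups.

\section{The main computation}

\begin{theorem}\label{main}
Let $X$ be a finite connected aspherical complex with word hyperbolic fundamental group $\pi$. Let $f:B\to X$ be a map from a nonempty finite complex, and let $n\geq\max\{2,\dim X\}$. Then there is a word hyperbolic group $G\supset\pi$ with a finite classifying complex of dimension $n$ such that
\begin{equation}\label{low}
H^j(G;\Z G)\,\cong\, H^j(f)\otimes_{\Z\pi}\Z G\qquad\mbox{for } j<n,
\end{equation}
and, as abelian groups,
\begin{equation}\label{top}
H^n(G;\Z G)\,\cong\,\big(H^n(f)\otimes_{\Z\pi}\Z G\big)\oplus F,
\end{equation}
where $F$ is free abelian.
\end{theorem}

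\begin{proof}
By Lemma \ref{skeleton} we may assume that $B=L$ is locally Cohen--Macaulay of dimension $n-1$; this replacement affects only the summand $F$. Take $Y$, $v$ and $M_\sigma$ from Proposition \ref{arrangement}. With $V=\{v\}$, put
$$S=S_v,\qquad M_\sigma^\circ=M_\sigma\cap Y^\circ,\qquad S_\sigma=M_\sigma\cap S.$$
Since $M_\sigma$ is full, $S_\sigma$ is the link of $v$ in $M_\sigma$.

We have $M^\circ_\sigma\cap M^\circ_\tau=M^\circ_{\sigma\cap\tau}$ and $M^\circ_\emptyset=\emptyset$. As simplices are contractible, induction on $|\sigma|$ produces a cellular map
$$h:Y^\circ\to L\qquad\mbox{with}\qquad h(M^\circ_\sigma)\subset\sigma\quad\mbox{for all }\sigma.$$
Attach $Y^\circ$ to $L\subset\Cyl(f)$ along $h|_S$ and consider the complexes
$$K=Y^\circ\cup_{h|_S}\Cyl(f),\qquad E=Y^\circ\cup_{h|_S}L,\qquad E_\sigma=M^\circ_\sigma\cup_{h|_{S_\sigma}}\sigma.$$
Both $K$ and $K(Y,V,f\circ h)$ are homotopy equivalent, relative to $X$, to $Y^\circ\cup_{f\circ h|_S}X$. By Theorem \ref{aspherical}, $K$ is aspherical, $G=\pi_1(K)$ is word hyperbolic, and $\pi$ injects into $G$. The dimension of $K$ is $n$.

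Next we check the hypotheses of Proposition \ref{concentrated} for $E$ and $A=\Z G$. The subcomplexes $E_\sigma$ cover $E$ and intersect as required. For $\sigma\neq\emptyset$ there are homotopy equivalences
$$E_\sigma\to E_\sigma/\sigma=M^\circ_\sigma/S_\sigma\leftarrow M_\sigma,$$
where the second collapses the star of $v$. In the same way $K/\Cyl(f)=Y^\circ/S$ is homotopy equivalent to $Y$. Under these equivalences the composite $E_\sigma\to K\to K/\Cyl(f)$ becomes the inclusion $M_\sigma\to Y$. So the fundamental group of each component of $E_\sigma$ injects into $G$.

By (\ref{induce}), the group $H^*(E_\sigma;\Z G)$ is therefore a direct sum of copies of the compactly supported cohomology of the universal coverings of the components of $M_\sigma$. These coverings are contractible manifolds of dimension $|\sigma|$ without boundary. By Poincar\'e duality each contributes a single $\Z$, in degree $|\sigma|$. Proposition \ref{concentrated} now shows that $H^*(E;\Z G)$ is free abelian and concentrated in degree $n$.

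Finally, excision and (\ref{induce}) give
$$H^j(K,E;\Z G)\,\cong\, H^j(\Cyl(f),L;\Z G)\,\cong\, H^j(f)\otimes_{\Z\pi}\Z G.$$
The exact sequence of the pair $(K,E)$ reads
$$H^{j-1}(E;\Z G)\to H^j(f)\otimes_{\Z\pi}\Z G\to H^j(G;\Z G)\to H^j(E;\Z G).$$
For $j<n$ both outer terms vanish, which proves (\ref{low}). For $j=n$ the left term vanishes and the image of the last map is free abelian, which proves (\ref{top}).
\end{proof}

The hyperbolicity of $\pi$ is a mild restriction, thanks to the construction of E.~Rips \cite{Ri}.

\begin{lemma}\label{rips}
Let $\Gamma$ be a finitely presented group and $M$ a finitely presented right $\Z\Gamma$-module. There are an aspherical presentation $2$-complex $X$, finite and with word hyperbolic fundamental group $\pi$, and an epimorphism $\pi\to\Gamma$, such that $M$ is finitely presented over $\Z\pi$. The complex $X$ and this presentation of $M$ can be computed from the given presentations.
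\end{lemma}

\begin{proof}
The algorithm of Rips yields a finite $C'(1/6)$ presentation, without proper powers, of a group $\pi$ which maps onto $\Gamma$ with kernel generated by two of the generators, $a$ and $b$. Such a presentation is aspherical and defines a hyperbolic group. As a right module, $\Z\Gamma$ is the quotient of $\Z\pi$ by $(a-1)\Z\pi+(b-1)\Z\pi$. To present $M$ over $\Z\pi$, lift the given relations and add $x(a-1)=x(b-1)=0$ for every generator $x$.
\end{proof}

\begin{example}\label{rational}
We construct a finitely presented module which is a nonzero vector space over $\Q$. Let $R_0$ be the unital ring with generators $a,b,d,w,y,z$ and relations
$$ba=1,\quad zy=1,\quad da=0,\quad dy=y(d+1),\quad w(d+1)=1.$$
Then $dy^ka=ky^ka$ for $k\geq0$, and hence
$$1=bz^kw(d+1)y^ka=(k+1)\,bz^kwy^ka.$$
So $R_0$ is a $\Q$-algebra. To see that it is nonzero, let $U=\bigoplus_{k\geq0}U_k$ be a sum of copies of a rational vector space of countably infinite dimension. Let $d$ act on $U_k$ as $k$, let $y$ be the shift $U_k\to U_{k+1}$, and let $a$ be an isomorphism $U\to U_0$. Take for $b,z,w$ left inverses of $a,y,d+1$. All the relations hold.

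The ring $M$ of $2\times2$ matrices over $R_0$ is finitely presented. It is generated by finitely many elementary matrices, which are units. Hence $M=\Z\Phi/I$, where $\Phi$ is a free group of finite rank and $I$ is a finitely generated two-sided ideal. Let $\Gamma=\Phi\times\Phi$ act by $m\cdot(g_1,g_2)=g_1^{-1}mg_2$. Then $\Z\Phi$ is the permutation module on the cosets of the diagonal subgroup. As this subgroup is finitely generated, $\Z\Phi$ is finitely presented over $\Z\Gamma$. The submodule $I$ is finitely generated, so $M$ is finitely presented as well.
\end{example}

\begin{corollary}\label{modules}
Let $M$ be a finitely presented module over the integral group ring of a finitely presented group, and let $i\geq3$. There is a torsion-free hyperbolic group $G$ such that $H^i(G;\Z G)$ is additively a direct sum of one or more copies of $M$. In particular, $H^i(G;\Z G)$ can be a nonzero rational vector space.
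\end{corollary}

\begin{proof}
Take $X$ from Lemma \ref{rips}. Apply Lemma \ref{realize} to a presentation matrix of $M$, and then Theorem \ref{main} with $n=i+1$. For the last assertion use Example \ref{rational}.
\end{proof}

\section{Cohomological dimension over various rings}

The summand $F$ in (\ref{top}) hides the influence of $f$ on the cohomological dimension. In dimension three it can be avoided by taking for $Y$ the cubical complex of a right-angled Coxeter group.

\begin{theorem}\label{dimension}
Let $X$ be a finite aspherical presentation complex with word hyperbolic fundamental group $\pi$, and let $M$ be a finitely presented right $\Z\pi$-module. There is a word hyperbolic group $G$, with a finite classifying complex of dimension at most three, such that for every nonzero commutative ring $R$
\begin{equation}\label{cd}
\cd_RG=3\quad\Longleftrightarrow\quad M\otimes_\Z R\neq0.
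\end{equation}
A presentation of $G$ can be computed from $X$ and a presentation of $M$.
\end{theorem}

\begin{proof}
Lemma \ref{realize} with $i=3$ gives a presentation complex $B$ and a map $f:B\to X$ such that
\begin{equation}\label{three}
H^3(f;A)\cong M\otimes_{\Z\pi}A
\end{equation}
for all $A$. Every finite simplicial complex of dimension at most two has an explicit subdivision which is flag and has no induced cycle of length four \cite{Dr}, \cite{PS}. Let $L$ be such a triangulation of $B$, with vertices $1,\dots,m$. Put
$$Y=\bigcup_{\sigma\in L}\{x\in[-1,1]^m;\ |x_j|=1\mbox{ for }j\notin\sigma\},\qquad V=\{\pm1\}^m.$$
This is a connected cubical complex with vertex set $V$, and all vertex links are isomorphic to $L$. By Gromov's criterion it has a piecewise hyperbolic, locally CAT$(-1)$ metric; see \cite[4.2.C]{Gr} and \cite[Appendix I]{Da}.

The group $V$ acts on $Y$ by changes of signs. Let $Z\subset Y$ be the set of points with at least one zero coordinate; it is a complex of dimension at most two. The chamber $Y\cap[0,1]^m$ is a cone with apex $(1,\dots,1)$ and base $Z_0=Z\cap[0,1]^m$, and $Z_0$ is homeomorphic to $L$. We give $Z$ and $Z_0$ the cell structures formed by unit cubes, and regard $f$ as a cellular map $Z_0\to X$.

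Subdivide $Y$ as in \S\ref{construction}. Then $Y^\circ$ deformation retracts radially onto $Z$. Let $g$ be the composite of this retraction, the folding map $Z\to Z_0$, and $f$. The complex $K(Y,V,g)$ is homotopy equivalent to
$$K=Z\cup\bigcup_{\epsilon\in V}X_\epsilon,$$
where $X_\epsilon$ is a copy of $\Cyl(f)$ attached along $\epsilon Z_0$. By Theorem \ref{aspherical}, $K$ is aspherical, $G=\pi_1(K)$ is word hyperbolic, and each $\pi_1(X_\epsilon)$ injects into $G$. We have $\dim K\leq3$. Van Kampen's theorem produces a presentation of $G$ from the finite complex $Z$ and the explicit homomorphism $\pi_1(L)\to\pi$.

Suppose that $M\otimes R=0$. Since $\dim Z\leq2$, the map
$$\bigoplus_\epsilon H^3(X_\epsilon,\epsilon Z_0;RG)=H^3(K,Z;RG)\to H^3(G;RG)$$
is onto. By (\ref{three}) its source is a direct sum of copies of $M\otimes R$. Thus $H^3(G;RG)=0$. For a group with a finite classifying complex, $\cd_RG$ is the largest degree in which $H^*(G;RG)$ is nonzero; the proof of \cite[VIII.6.7]{Br} works over $R$. Hence $\cd_RG\leq2$.

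Suppose that $M\otimes R\neq0$. Regard $R\pi$ as a coefficient system on $K$ by means of the folding map $K\to\Cyl(f)$. Let $\iota_\epsilon:\Cyl(f)\to K$ be the inclusion of $X_\epsilon$. For a cellular cochain $c$ on $K$ put
$${\rm Alt}(c)=\sum_{\epsilon\in V}\epsilon_1\cdots\epsilon_m\,\iota_\epsilon^*c.$$
Every cell of $Z_0$ lies in a hyperplane $x_j=0$. On such a cell, terms whose indices differ only in $\epsilon_j$ cancel. So ${\rm Alt}$ is a cochain map
$$C^*(K;R\pi)\to C^*(\Cyl(f),Z_0;R\pi).$$
It is left inverse to the extension by zero from $X_{(1,\dots,1)}$, which is also a cochain map. Therefore $H^3(f;R\pi)\cong M\otimes R$ is a direct summand of $H^3(G;R\pi)$, and $\cd_RG=3$.
\end{proof}

\begin{corollary}\label{fields}
There is a torsion-free hyperbolic group $G$ with $\cd_\Q G=3$ and $\cd_{\F_p}G=2$ for every prime $p$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{rips} and Theorem \ref{dimension} to the module of Example \ref{rational}. We obtain $\cd_\Q G=3$ and $\cd_{\F_p}G\leq2$. A torsion-free group of dimension at most one over a field is free \cite{Du}, so equality holds.
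\end{proof}

The use of the Rips construction to obtain unsolvable problems for hyperbolic groups appears in \cite{Ri} and \cite{BMS}. Theorem \ref{dimension} carries it over to the boundary.

\begin{corollary}\label{undec}
There is no algorithm which, given a finite presentation of a torsion-free hyperbolic group $G$ with $\cd\, G\leq3$, decides whether $\cd\, G=3$. The same is true of the conditions $\dim\partial G=2$ and $\check H^2(\partial G;\Z)\neq0$.
\end{corollary}

\begin{proof}
Let $\Gamma$ be given by a finite presentation. Fox derivatives provide a finite presentation of the augmentation ideal $M\subset\Z\Gamma$, and $M=0$ if and only if $\Gamma$ is trivial. Lemma \ref{rips} and Theorem \ref{dimension} produce a presentation of a group $G$ of the stated kind, with $\cd\, G=3$ if and only if $\Gamma\neq1$. The latter condition is undecidable by the Adian--Rabin theorem. The three conditions are equivalent, because $\check H^2(\partial G;\Z)\cong H^3(G;\Z G)$ and $\dim\partial G=\cd\, G-1$ by \cite{BM}.
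\end{proof}

\section{Calculation of dualizing modules}

\begin{theorem}\label{dual}
Let $n\geq3$, and let $P=a_0+a_1t+\dots+a_dt^d$ be an integral polynomial with $a_0a_d\neq0$ and $\gcd(a_0,\dots,a_d)=1$. There is a word hyperbolic duality group $G$ of dimension $n$, with a finite $n$-dimensional classifying complex, whose dualizing module is additively
\begin{equation}\label{D}
D\,\cong\,\Big(\bigoplus_1^\infty\Lambda/(P)\Big)\oplus F,
\end{equation}
with $F$ free abelian. The group $D$ is free abelian if and only if $|a_0|=|a_d|=1$.
\end{theorem}

\begin{proof}
Let $f:B\to S^1$ be the map of Example \ref{poly} with $i=n$. Then $H^n(f)\cong\Lambda/(P)$, and $H^j(f)=0$ for $j\neq n$. Let $G\supset\Z$ be the group given by Theorem \ref{main}. The groups $H^j(G;\Z G)$ vanish for $j<n$ by (\ref{low}), and for $j>n$ for reasons of dimension. Since $H^0(G;\Z G)=H^1(G;\Z G)=0$, the group $G$ has one end, so $\Z$ has infinite index in it. Now (\ref{top}) shows that $D=H^n(G;\Z G)$ has the form (\ref{D}).

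The polynomial $P$ is primitive, so $\Lambda/(P)$ is torsion-free by Gauss's lemma. Hence $D$ is torsion-free, and $G$ is a duality group of dimension $n$ by the criterion recalled in \S\ref{basic}.

By (\ref{D}), $D$ is free if and only if $\Lambda/(P)\cong H^{n-1}(B;\Lambda)$ is free. The eigenvalues of $t$ on $T_{n-2}=H_{n-2}(\tilde B;\Q)$ are the roots of $P$. By Theorem \ref{criterion}, freeness is therefore equivalent to all these roots being algebraic units. This means that $P/a_d$ is integral with constant term $\pm1$, that is, $|a_0|=|a_d|=1$.
\end{proof}

Thus, in this family, the dualizing module is free precisely when the generator of $H_{n-2}(\tilde B;\Z)$ is movable to both ends. Take $P=1-2t$, so that $\Lambda/(P)\cong\Z[1/2]$ and $D$ has the form (\ref{answer}). Together with Lemma \ref{ml}, this answers the questions with which we began.

\begin{corollary}\label{final}
For every $n\geq3$ there is a word hyperbolic duality group of dimension $n$ whose dualizing module contains $\Z[1/2]$ and so is not free abelian. The homology at infinity of this group is not semistable in degree $n-1$.
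\end{corollary}

\end{document}
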